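\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ctop}{\mathcal{C}^{\mathrm{top}}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollaryD}{Corollary D}
\newtheorem*{claim1}{Claim 1}
\newtheorem*{claim2}{Claim 2}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark0}{Remark}
\newtheorem*{convention}{Convention}

\begin{document}

\title[Satellite maps and Heisenberg groups]{Satellite maps, Heisenberg groups and Casson-Gordon style invariants of knots}
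\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hedden's conjecture on satellite homomorphisms for every winding number other than $0$ and $\pm1$: no such pattern induces a homomorphism of the smooth or the topological knot concordance group. The proof uses Casson-Gordon type representations built from finite Heisenberg groups, together with a mod $q$ estimate for twisted homology due to Friedl-Powell and M.~H.~Kim. With the rational version of these groups, we also prove that the $(2,1)$-cable of the figure-eight knot has infinite order in the topological concordance group. In particular, it is not topologically slice.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{pattern} is an oriented knot $P$ in the solid torus. Tying the solid torus into a knot $J$, with the zero framing, produces the satellite $P(J)$. The assignment $J\mapsto P(J)$ descends to a self-map of the smooth concordance group $\mathcal{C}$ and of the topological concordance group $\Ctop$. These maps supply most of the examples in the subject, but their interaction with connected sum is poorly understood.

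In the topological category, satellites are usually studied with Levine-Tristram signatures, Casson-Gordon invariants \cite{CG78,CG86} and von Neumann $\rho$-invariants \cite{COT03,COT04}. The standard satellite formulas for these invariants apply to representations which kill the longitude of the companion $J$. In this paper we use representations in which this longitude survives. They detect how the companion is glued to the pattern.

\subsection*{Satellite maps and Hedden's conjecture}
Hedden conjectured that a pattern induces a homomorphism of $\mathcal{C}$ only if it acts as the zero map, the identity or reversal (see \cite{Mil23,JKM}). By the satellite formula for signatures, a pattern of winding number $w$ with $|w|\geq2$ acts in none of these ways. So the conjecture predicts that it is never a homomorphism.

In the smooth category, the Whitehead, cable and Mazur patterns are not homomorphisms \cite{Gom86,Hed09,Lev16}. Lidman, Miller and Pinz\'on-Caicedo \cite{LMP} gave an obstruction in terms of linking numbers in branched covers. Johanningsmeier, H.~Kim and Miller \cite{JKM} then proved the conjecture when $w$ is even and not divisible by $8$. In the topological category, Miller \cite{Mil23} used Casson-Gordon invariants to exclude particular patterns of each winding number other than $\pm1$. To our knowledge, the topological question was open even for the $(2,1)$-cable.

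We treat all patterns with $|w|\geq 2$, in both categories. The unknot is denoted by $U$, the concordance inverse of $J$ by $-J$, and the $m$-fold connected sum by $mJ$.

\begin{theoremA}
Let $P$ be a pattern of winding number $w$ with $|w|\geq2$. Then neither $J\mapsto P(J)$ nor $J\mapsto P(J)\mathbin{\#}-P(U)$ is a homomorphism of $\mathcal{C}$ or of $\Ctop$.
\end{theoremA}

This follows from a much stronger failure of additivity. We write $\Phi_r$ for the $r$th cyclotomic polynomial.

\begin{theoremB}
Let $P$ be a pattern of winding number $w$ with $|w|\geq2$. Let $a,b$ be distinct primes not dividing $w$ such that $\Phi_{ab}$ does not divide the Alexander polynomial of $P(U)$, and let $T$ be the $(a,b)$ torus knot. Then $P(T),P(2T),P(3T),\ldots$ are linearly independent in the quotient of $\Ctop$ by the subgroup generated by $P(U)$.
\end{theoremB}

\begin{remark0}~
\begin{enumerate}
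\item In the language of Dai, Hedden, Mallick and Stoffregen \cite{DHMS}, Theorem B says that every pattern with $|w|\geq2$ is rank-expanding, even topologically.
\item We prove nothing about the winding numbers $0$ and $\pm1$.
\end{enumerate}
\end{remark0}

The proof starts from the dimension estimate which M.~H.~Kim \cite[Theorem 2.3]{Kim} derived from the injectivity theorem of Friedl and Powell \cite{FP12}. It bounds twisted homology by mod $q$ homology, provided that the representation sends the commutator subgroup to a $q$-group. In \cite{Kim} it is applied to metabelian representations, but the $q$-group need not be abelian. We apply it to Heisenberg groups, in which the longitudes of the companions become central elements. We then compare two twisted Milnor signatures. The contributions of the companions cancel, and each pattern contributes an unknown integer. The connected sum contributes a sawtooth function of the longitudes, whose fractional part gives the obstruction.

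\subsection*{Cabling and the figure-eight knot}
The figure-eight knot has order two in $\mathcal{C}$. Kawauchi observed that its $(2,1)$-cable bounds a disk in a rational homology ball (see \cite{Kaw09}), and asked whether it is slice. Miyazaki \cite{Miy94} showed that it is not homotopy ribbon. Dai, Kang, Mallick, Park and Stoffregen \cite{DKMPS} proved that it has infinite order in $\mathcal{C}$, and Kang, Park and Taniguchi \cite{KPT} extended this to other cables. Their methods are smooth and do not address topological sliceness.

\begin{theoremC}
The $(2,1)$-cable of the figure-eight knot has infinite order in $\Ctop$.
\end{theoremC}

The kernel of the map from $\Ctop$ to the rational concordance group contains $(\Z/2)^\infty$ by work of Cha \cite{Cha07}. The smooth kernel contains $\Z^\infty$ by Hom, Kang, Park and Stoffregen \cite{HKPS}. Theorem C and Kawauchi's observation give the following.

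\begin{corollaryD}
The kernel of the map from $\Ctop$ to the topological rational concordance group contains an element of infinite order.
\end{corollaryD}

\section{Casson-Gordon type representations and Heisenberg groups}\label{sec:rep}

This section recalls the dimension estimate and constructs the representations to which it will be applied.

\begin{convention}~
\begin{enumerate}
\item \emph{Slice} means topologically slice. The exterior and the zero surgery of a knot $K$ are $E_K$ and $M_K$. If $W$ is a slice disk exterior for $K$, then $\partial W=M_K$, and the inclusion of a meridian $\mu$ into $W$ is a homology equivalence.
\item Each space $X$ comes with a map to $S^1$, inducing $\psi\colon\pi_1X\to\Z$. For $E_K$, $M_K$ and $W$, it is the abelianization with $\psi(\mu)=1$. Subspaces carry the restricted map. The pullback of $\R\to S^1$ is $\wt X$, which may be disconnected, and $t$ generates its deck group.
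\item A representation $\beta\colon\pi_1X\to U(d)$ makes $\C(t)^d$ a local system, by $g\mapsto t^{\psi(g)}\beta(g)$. We call $(X,\beta)$ \emph{acyclic} if the homology of $X$ in this system vanishes. Equivalently, $H_*(\wt X;\beta)$ is finite dimensional.
\end{enumerate}
\end{convention}

\subsection{The dimension estimate}
Let $G$ be a group with an epimorphism $\psi\colon G\to\Z$, and let $q$ be a prime. We say that $\beta\colon G\to U(d)$ is of \emph{Casson-Gordon type at $q$} if $\beta(\Ker\psi)$ is a finite $q$-group. The following is the case of \cite[Theorem 2.3]{Kim} in which the auxiliary finite cover is trivial and no cycles are specified. It rests on \cite[Theorem 3.1]{FP12}.

\begin{theorem}\label{thm:estimate}
Let $\beta$ be of Casson-Gordon type at $q$, and let $C_*$ be a chain complex of finitely generated projective $\Z G$-modules. Then, for all $j$,
\[
\dim_{\C(t)}H_j(\C(t)^d\otimes_{\Z G}C_*)\leq d\cdot\dim_{\Z/q}H_j(\Z/q\otimes_{\Z G}C_*).
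\]
\end{theorem}

\begin{lemma}\label{lem:acyclic}
Let $W$ be a slice disk exterior and let $\beta\colon\pi_1W\to U(d)$ be of Casson-Gordon type. Then $(W,\beta)$ and $(\partial W,\beta)$ are acyclic.
\end{lemma}

\begin{proof}
Theorem \ref{thm:estimate} gives $H_*(W,\mu;\C(t)^d)=0$. The circle $\mu$ is acyclic because $\det(t\beta(\mu)-1)\neq0$. Hence $W$ is acyclic. Since $\beta$ is unitary, duality gives $H_*(W,\partial W;\C(t)^d)=0$, so $\partial W$ is acyclic too.
\end{proof}

\subsection{Heisenberg groups}
Let $k$ be a field of characteristic different from $2$, let $V$ be a $k[t^{\pm1}]$-module of finite dimension over $k$, and let $\epsilon=\pm1$. Denote by $Z_\epsilon(V)$ the generalized $\epsilon$-eigenspace of $t$ in $\Lambda^2V$. Let $p\colon\Lambda^2V\to Z_\epsilon(V)$ be the $t$-equivariant projection.

\begin{definition}
The \emph{Heisenberg group} $Q_\epsilon(V)$ is the set $V\times Z_\epsilon(V)$ with the product
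\[
(v,z)(v',z')=\bigl(v+v',\ z+z'+\tfrac12p(v\wedge v')\bigr).
\]
We let $t$ act on both coordinates, and put $\Gamma_\epsilon(V)=Q_\epsilon(V)\rtimes\langle t\rangle$.
\end{definition}

The commutator of $(v,z)$ and $(v',z')$ is $(0,p(v\wedge v'))$. A module map $g\colon V\to V'$ induces a homomorphism $\Gamma_\epsilon(g)$, which is injective if $g$ is.

Suppose that $X$ is connected and $\mu\in\pi_1X$ has $\psi(\mu)=1$. A module map $H_1(\wt X;\Z)\to V$ then determines a homomorphism
\begin{equation}\label{eq:metabelian}
\pi_1X\to V\rtimes\langle t\rangle,\qquad g\mapsto[g\mu^{-\psi(g)}]\cdot t^{\psi(g)}.
\end{equation}
Let $k_\epsilon$ be the rank one local system on which $g$ acts by $\epsilon^{\psi(g)}$. The next lemma is a twisted form of Stallings' argument on central series \cite{Sta65}.

\begin{lemma}\label{lem:lift}
If $H^2(X;k_\epsilon)=0$, then \eqref{eq:metabelian} lifts to a homomorphism $\pi_1X\to\Gamma_\epsilon(V)$. If $H^1(X;k_\epsilon)=0$, then any two lifts are conjugate.
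\end{lemma}

\begin{proof}
The kernel of $\Gamma_\epsilon(V)\to V\rtimes\langle t\rangle$ is the abelian group $Z=Z_\epsilon(V)$. As a $\pi_1X$-module, it has a finite filtration with quotients $k_\epsilon$. So $H^j(X;k_\epsilon)=0$ implies $H^j(X;Z)=0$. The obstruction to lifting lies in $H^2(\pi_1X;Z)$, which injects into $H^2(X;Z)$. Lifts up to conjugation by $Z$ are classified by $H^1(X;Z)$.
\end{proof}

\section{Twisted Milnor signatures}\label{sec:milnor}

Here we collect the properties of Milnor's signatures that we need. They go back to Milnor \cite{Mil68} and, with unitary coefficients, to Neumann \cite{Neu79}; see also \cite{KL99}.

Let $X$ be a compact oriented $n$-manifold such that $(X,\beta)$ and $(\partial X,\beta)$ are acyclic. Let $F\subset\wt X$ be the preimage of a regular value of $\wt X\to\R$. Its class $[F]\in H_{n-1}(\wt X,\partial\wt X)$ is $t$-invariant. \emph{Milnor duality} states that the pairing
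\[
H^j(\wt X,\partial\wt X;\beta)\times H^{n-1-j}(\wt X;\beta)\to\C,\qquad(x,y)\mapsto\langle x\cup\bar y,[F]\rangle
\]
is nonsingular. Here the cup product uses the hermitian metric on $\C^d$.

\begin{definition}
For $n=3$, let $h_X(x,y)=\sqrt{-1}\,\langle x\cup\bar y,[F]\rangle$. This is a $t$-invariant hermitian form on $H^1(\wt X,\partial\wt X;\beta)$, possibly degenerate. For $z\in S^1$, the \emph{Milnor signature} $\sigma_z(X,\beta)$ is the signature of $h_X$ on the generalized $z$-eigenspace of $t$.
\end{definition}

The generalized eigenspace of a number $z\in S^1$ is orthogonal to all the others. The signatures are additive under direct sums of representations. Tensoring $\beta$ with a character $\tau^\psi$, where $\tau\in S^1$, does not change the local system on $\wt X$. It multiplies the action of $t$ by $\tau$, which fixes our convention for this action.

\begin{lemma}\label{lem:slice}
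Let $W$ and $\beta$ be as in Lemma \ref{lem:acyclic}, and let $M=\partial W$. The image $L$ of $H^1(\wt W;\beta)\to H^1(\wt M;\beta)$ satisfies $L=L^\perp$. Consequently, $\sigma_z(M,\beta)=0$ for all $z$.
\end{lemma}

\begin{proof}
For $y\in H^1(\wt M;\beta)$ and $x\in H^1(\wt W;\beta)$, the number $h_M(y,x|_{\wt M})$ is, up to a unit, the Milnor pairing of the coboundary $\delta y\in H^2(\wt W,\wt M;\beta)$ with $x$. By Milnor duality for $W$, we have $y\in L^\perp$ if and only if $\delta y=0$, that is, $y\in L$. Since $L$ is $t$-invariant, it meets the generalized $z$-eigenspace in a lagrangian.
\end{proof}

\begin{lemma}\label{lem:additive}
Let $M$ be a closed oriented $3$-manifold with $(M,\beta)$ acyclic. Cut $M$ into pieces $X_1,\ldots,X_l$ along disjoint tori, on each of which $\psi$ is nonzero. Then the pieces are acyclic, and $\sigma_z(M,\beta)=\sum_i\sigma_z(X_i,\beta)$.
\end{lemma}

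\begin{proof}
The tori are acyclic, so the pieces are acyclic by Mayer-Vietoris. Let $\mathcal{T}\subset\wt M$ be the preimage of the tori. The map
\[
j\colon\textstyle\bigoplus_iH^1(\wt X_i,\partial\wt X_i;\beta)=H^1(\wt M,\mathcal{T};\beta)\to H^1(\wt M;\beta)
\]
commutes with $t$ and preserves the forms. Suppose that $y$ is orthogonal to its image $I$. By Milnor duality for the $X_i$, the class $y$ vanishes on every $\wt X_i$. Hence it vanishes on $\mathcal{T}$, so $y\in I$. Thus $I^\perp\subset I$. A nonsingular form has the same signature as its restriction to such a subspace. Apply this to the generalized $z$-eigenspace.
\end{proof}

Define $f\colon\R/\Z\to\R$ by $f(0)=0$ and $f(x)=1-2x$ for $0<x<1$. Note that $f(x)\equiv-2x\pmod\Z$.

\begin{lemma}\label{lem:compute}~
\begin{enumerate}
\item If $\psi(\pi_1X)\subset w\Z$ and $\zeta^w=1$, then $\sigma_1(X,\beta)=\sigma_\zeta(X,\beta)$.
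\item Let $X=\Sigma\times S^1$, where $\Sigma$ is a planar surface and $\psi$ is induced by the projection to $S^1$. Let $\beta=\tau^\psi\otimes\xi$, where $\xi\colon\pi_1\Sigma\to S^1$ takes the values $\exp(2\pi\sqrt{-1}\,x_i)$ on the boundary curves. Then $\sigma_z(X,\beta)=0$ for $z\neq\tau$, and
\[
\sigma_\tau(X,\beta)=\kappa\sum_if(x_i),
\]
where $\kappa=\pm1$ depends only on orientation conventions.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The character $\zeta^\psi$ is trivial, and tensoring with it multiplies the eigenvalues of $t$ by $\zeta$.

(2) We have $\wt X=\Sigma\times\R$, and $t$ acts as the scalar $\tau$. So $\sigma_\tau$ is the signature of $\Sigma$ with coefficients in $\xi$. Boundary curves with $x_i=0$ can be capped off without changing it. If none remain, the signature is zero. Otherwise, represent the remaining $x_i$ in $(0,1)$. By \cite[Corollary 2.21]{DM86}, the two indices of inertia are $\sum x_i-1$ and $\sum(1-x_i)-1$.
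\end{proof}

\section{Longitudes of companions and satellite maps}\label{sec:main}

In this section we prove Theorems A and B. Reversing the orientation of $P$ reverses every $P(J)$, and reversal is an automorphism of $\Ctop$. So we may assume that $w\geq2$.

Let $E_P$ be the exterior of $P$ in the solid torus, so that $E_{P(J)}=E_P\cup E_J$. Let $\lambda$ be the longitude of the solid torus, which is identified with the longitude of $J$. The group $H_1(E_P)$ is freely generated by $\lambda$ and the meridian of $P$, and the longitude of $P(J)$ represents $w\lambda$. Killing $\lambda$ in $\pi_1E_P$ gives $\pi_1E_{P(U)}$.

\subsection{The bivector of a companion}\label{sec:bivector}
Fix an integer $r>1$ prime to $w$. Let $P_1,\ldots,P_k$ be patterns of winding number $w$ such that $\Phi_r$ divides the Alexander polynomial of no $P_i(U)$. Suppose that
\[
K=P_1(J_1)\mathbin{\#}\cdots\mathbin{\#}P_k(J_k)
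\]
is slice, with slice disk exterior $W$, and put $M=M_K$. Then
\begin{equation}\label{eq:decomposition}
M=(\Sigma\times S^1)\cup\bigcup_iE_{P_i}\cup\bigcup_iE_{J_i},
\end{equation}
where $\Sigma$ is a sphere with $k$ holes. The $S^1$ factor is the meridian $\mu$, and the boundary curves of $\Sigma$ are the longitudes of the knots $P_i(J_i)$. The pieces meet in tori on which $\psi\neq0$, and $\psi(\pi_1E_{J_i})=w\Z$.

Let $A$ be the image of $H_1(\wt W;\Z)$ in the $\Phi_r$-primary summand of $H_1(\wt W;\Q)$. It is torsion free, finitely generated over $\Z[t^{\pm1}]$, and annihilated by a power of $\Phi_r$. Hence it is a free abelian group of finite rank.

The preimage of $E_{J_i}$ in $\wt M$ consists of $w$ copies of the usual infinite cyclic cover of $E_{J_i}$. Choose one of them, $\widehat E_i$, and lift a Seifert surface of $J_i$ to $F_i\subset\widehat E_i$. Write $\partial F_i=\prod_j[a_j,b_j]$ for a standard basis of $\pi_1F_i$. The \emph{bivector} of $J_i$ is
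\[
\omega_i=\sum_j[a_j]\wedge[b_j]\in\Lambda^2A.
\]
With untwisted coefficients, $H^1(\widehat E_i,\partial\widehat E_i;\C)\to H^1(\widehat E_i;\C)$ is an isomorphism. So for $x,y\in\Hom(A,\C)\subset H^1(\wt W;\C)$ we can evaluate $x\cup y$ on $F_i$, and
\begin{equation}\label{eq:cup}
\langle x\wedge y,\omega_i\rangle=\langle x\cup y,[F_i]\rangle.
\end{equation}
It follows that $\omega_i$ is fixed by $t^w$. On the subspace of $\Lambda^2A\otimes\C$ fixed by $t^w$, the map $t$ is diagonalizable, and its eigenvalues are both $w$th and $r$th roots of unity. Since $\gcd(r,w)=1$, we conclude that $\omega_i$ is fixed by $t$.

The key step is the following constraint on the bivectors. It involves nothing about the patterns beyond the assumptions already made.

\begin{proposition}\label{prop:line}
For every line $\ell\subset\Lambda^2A\otimes\Q$, the sum of those $\omega_i$ which lie in $\ell$ is zero.
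\end{proposition}

\subsection{Proof of Proposition \ref{prop:line}}
Let $I=\{i\mid\omega_i\in\ell\}$. We may assume that $\omega_i\neq0$ for some $i\in I$. Let $\omega$ generate $\ell\cap\Lambda^2A$, and write $\omega_i=c_i\omega$ for $i\in I$. Choose a prime $q$ so large that
\begin{enumerate}
\item $q>2w$ and $q>|\sum_{i\in I}c_i|$, and
\item $\omega$ and $\omega_j$ are linearly independent modulo $q$ for every $j\notin I$.
\end{enumerate}
Put $V=A/qA$, $Z=Z_1(V)$, $Q=Q_1(V)$ and $\Gamma=\Gamma_1(V)$. Let $C\subset Z$ be the subspace fixed by $t$. It is a central subgroup of $\Gamma$. It contains the reductions $s$ and $s_i$ of $\omega$ and $\omega_i$.

Since $H^2(W;\Z/q)=0$, Lemma \ref{lem:lift} gives a homomorphism $\phi\colon\pi_1W\to\Gamma$ lifting \eqref{eq:metabelian}. By the formula for commutators in $Q$, it sends the longitude of $J_i$ to $s_i$. As $s_i$ is central, this does not depend on base paths.

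\begin{claim1}
The group $\phi(\pi_1E_{P_i})$ is generated by $s_i$ and the image of a meridian of $P_i$. In particular, it is abelian.
\end{claim1}

\begin{proof}[Proof of Claim 1]
Let $G=\pi_1E_{P_i(U)}$. The homomorphism $\pi_1E_{P_i}\to A\rtimes\langle t\rangle$ kills $\lambda$, so it factors through $G$. It induces a module map $G'/G''\to A$. This map is zero, because $A$ is torsion free and $\Phi_r$ does not divide the Alexander polynomial of $P_i(U)$.

Now $\phi$ induces a homomorphism $G\to\Gamma/\langle s_i\rangle$, and we have shown that it sends $G'$ into $Z/\langle s_i\rangle$. The resulting module map $G'/G''\to Z/\langle s_i\rangle$ is also zero, since $t-1$ is surjective on the source and nilpotent on the target. So $G$ has cyclic image, generated by the meridian.
\end{proof}

Next we define the representations. The map $t^r$ is unipotent on $V$, so $t^{rq^j}$ is central in $\Gamma$ for some $j$. Put $n=rq^{j+1}$, which is prime to $w$. Since $Q$ has exponent dividing $q$, we have $\phi(\mu)^n=t^n$. So in the finite group $\bar\Gamma=\Gamma/\langle t^n\rangle$, the meridian and $C$ generate a subgroup $\Z/n\times C$.

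For a character $\chi\colon C\to\R/\Z$, let $\beta_\chi$ be the unitary representation of $\bar\Gamma$ induced from $\exp(2\pi\sqrt{-1}\,\chi)$. We regard it as a representation of $\pi_1W$. It is of Casson-Gordon type at $q$. Since $C$ is central, its restriction to $\Z/n\times C$ consists of $N=[Q:C]$ copies of
\begin{equation}\label{eq:restriction}
\bigoplus_{\tau^n=1}\tau^\psi\otimes\exp(2\pi\sqrt{-1}\,\chi).
\end{equation}
The same holds with $\mu$ replaced by any conjugate.

\begin{claim2}
There are integer-valued functions $e_i$ on $\frac1q\Z/\Z$ such that, for every $\chi$,
\[
\sum_{i=1}^k\Bigl(e_i\bigl(\chi(s_i)\bigr)+\kappa f\bigl(w\chi(s_i)\bigr)\Bigr)=0,
\]
where $\kappa=\pm1$ is a fixed sign.
\end{claim2}

\begin{proof}[Proof of Claim 2]
Fix $\zeta\neq1$ with $\zeta^w=1$, and put $\nu(X)=\sigma_1(X,\beta_\chi)-\sigma_\zeta(X,\beta_\chi)$. By Lemma \ref{lem:slice}, $\nu(M)=0$. By Lemma \ref{lem:additive}, this is the sum of the values of $\nu$ on the pieces of \eqref{eq:decomposition}. We compute them in turn.

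First, $\nu(E_{J_i})=0$ by Lemma \ref{lem:compute}~(1).

Second, by Claim 1 and \eqref{eq:restriction}, the restriction of $\beta_\chi$ to $E_{P_i}$ is $N$ copies of a sum of $n$ characters. These send the meridian to the $n$th roots of unity, and send $\lambda$ to $\exp(2\pi\sqrt{-1}\,\chi(s_i))$. This sum depends on $\chi$ only through $\chi(s_i)$. Hence $\nu(E_{P_i})=Ne_i(\chi(s_i))$ for an integer-valued function $e_i$.

Third, by Claim 1, the longitude of $P_i(J_i)$ is sent to $ws_i\in C$. So \eqref{eq:restriction} and Lemma \ref{lem:compute}~(2) apply to $\Sigma\times S^1$. Only the summands with $\tau=1$ contribute to $\sigma_1$. No summand contributes to $\sigma_\zeta$, because $n$ is prime to $w$ and so $\zeta^n\neq1$. Thus $\nu(\Sigma\times S^1)=N\kappa\sum_if(w\chi(s_i))$.

Add these up and divide by $N$.
\end{proof}

Put $g_i(\theta)=e_i(\theta)+\kappa f(w\theta)$. Then $g_i(\theta)\equiv-2\kappa w\theta\pmod\Z$. Fix $\theta\in\frac1q\Z/\Z$, and average the equation of Claim 2 over all $\chi$ with $\chi(s)=\theta$. For $j\notin I$, the elements $s$ and $s_j$ are independent. So $\chi(s_j)$ is equidistributed in $\frac1q\Z/\Z$, and the average of the $j$th term does not depend on $\theta$. Therefore
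\[
\sum_{i\in I}g_i(c_i\theta)
\]
does not depend on $\theta$ either. For $\theta=0$ it is an integer. Taking $\theta=1/q$, we find that $q$ divides $2w\sum_{i\in I}c_i$. By the choice of $q$, we get $\sum_{i\in I}c_i=0$. \qed

\subsection{Proof of Theorems A and B}
Let $a$, $b$ and $T$ be as in Theorem B, and take $r=ab$. The Alexander polynomial of $T$ is $\Phi_r$. Keep the setting of Section \ref{sec:bivector}, with $J_i=m_iT$ for integers $m_i$.

Let $\alpha$ be a primitive $r$th root of unity. A subscript $\alpha$ will denote the generalized $\alpha$-eigenspace of $t$. On $H^1(\wt W;\C)_\alpha\subset\Hom(A,\C)$, consider the hermitian forms
\[
h_i(x,y)=\sqrt{-1}\,\langle x\wedge\bar y,\omega_i\rangle.
\]

\begin{lemma}\label{lem:definite}
There is a sign $\delta$, independent of $i$, such that $\delta m_ih_i$ is positive semidefinite. The rank of $h_i$ is $|m_i|$.
\end{lemma}

\begin{proof}
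The number $\alpha^w$ is a simple root of the Alexander polynomial of $T$. So the corresponding eigenspace of the Milnor form of $T$ is one dimensional and nonsingular. Let $\delta$ be its sign. Milnor forms add under connected sum and change sign under $J\mapsto-J$. Hence the $\alpha^w$-eigenspace in $H^1(\widehat E_i;\C)$ has dimension $|m_i|$, and is definite with the sign of $\delta m_i$.

Let $X_i\subset\wt M$ be the full preimage of $E_{J_i}$, and let
\[
H_i=H^1(X_i,\partial X_i;\C)_\alpha\cong H^1(X_i;\C)_\alpha.
\]
The $w$ components of $X_i$ are permuted cyclically by $t$. So restriction to $\widehat E_i$ identifies $H_i$ with the eigenspace above, and the two forms differ by the factor $w$. By \eqref{eq:cup}, $wh_i$ is the pullback of the form on $H_i$ under the restriction $H^1(\wt W;\C)_\alpha\to H_i$.

It remains to see that this restriction is onto. Let $u\in H_i$ be orthogonal to its image. Use the notation of Lemmas \ref{lem:slice} and \ref{lem:additive}, with $\beta$ trivial. Then $j(u)\in L^\perp=L$, so $h_M(j(u),j(u))=0$. As $j$ preserves the forms and $H_i$ is definite, $u=0$.
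\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\bar P$ be obtained from $P$ by reflecting the circle factor of the solid torus and then reversing the orientation of the knot. It has winding number $w$, and $-P(J)=\bar P(-J)$. So a nontrivial relation of the kind excluded by the theorem gives a slice knot
\[
P_1(m_1T)\mathbin{\#}\cdots\mathbin{\#}P_k(m_kT),
\]
where each $P_i$ is $P$ or $\bar P$, $m_1\neq0$, and no $m_i$ equals $-m_1$. Summands with $m_i=0$ account for the multiples of $P(U)$.

By Lemma \ref{lem:definite}, $\omega_1\neq0$. Suppose that $\omega_i=c\omega_1$ with $c\neq0$. Then $h_i=ch_1$. Comparing ranks gives $|m_i|=|m_1|$, and so $m_i=m_1$. Comparing signs then gives $c>0$. Thus the bivectors on the line through $\omega_1$ add up to a positive multiple of $\omega_1$. This contradicts Proposition \ref{prop:line}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Only finitely many cyclotomic polynomials divide the Alexander polynomial of $P(U)$, so there are primes $a,b$ as in Theorem B. If one of the two maps were a homomorphism in either category, then $P(2T)-2P(T)$ would be a multiple of $P(U)$ in $\Ctop$. This is impossible by Theorem B.
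\end{proof}

\section{Von Neumann $\rho$-invariants and the cable of the figure-eight knot}\label{sec:cable}

We now prove Theorem C, using the groups $\Gamma_{-1}(V)$ over $\Q$. These are poly-torsion-free-abelian (PTFA), and the vanishing theorem of Cochran, Orr and Teichner takes the place of Lemma \ref{lem:slice}. Throughout, $J$ is the figure-eight knot and $K$ is its $(2,1)$-cable.

\subsection{The $\rho$-invariant of a nilmanifold}
For a closed oriented $3$-manifold $Y$ and a homomorphism $\phi$ from $\pi_1Y$ to a countable group, $\rho(Y,\phi)$ is the Cheeger-Gromov invariant \cite{ChG85}. It is the difference between the $L^2$ and the ordinary $\eta$-invariant. We use the following facts.

\begin{enumerate}
\item[(R1)] Composing $\phi$ with an injective homomorphism does not change $\rho$. If $Y$ bounds $X$ over the group, then $\rho$ is the difference between the $L^2$-signature and the signature of $X$ \cite[Section 5]{COT03}.
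\item[(R2)] If $Y$ is the zero surgery of a slice knot, the group is PTFA, and $\phi$ extends over a slice disk exterior, then $\rho(Y,\phi)=0$ \cite[Theorem 4.2]{COT03}.
\item[(R3)] If a homomorphism on the zero surgery of a connected sum kills the longitudes of the summands, then $\rho$ is the sum of the $\rho$-invariants of their zero surgeries. For the abelianization, $\rho$ is the integral of the Levine-Tristram signature \cite[Propositions 3.2 and 5.1]{COT04}.
\item[(R4)] Let $\widehat Y\to Y$ be a $d$-fold cyclic cover defined by a quotient of the image of $\phi$. Suppose that it extends to a cyclic cover of a compact oriented $4$-manifold, branched along a closed surface $B$, possibly empty. Then
\[
\rho(\widehat Y,\phi)-d\rho(Y,\phi)\equiv\pm\frac{d^2-1}{3d}\,B\cdot B\pmod\Z.
\]
\end{enumerate}
To see (R4), note that the $L^2$ $\eta$-invariant is multiplicative under such covers. So the left side is, up to sign, the sum of the Atiyah-Patodi-Singer invariants \cite{APS75} of the characters of $\Z/d$. These are computed in \cite[Lemma 3.1]{CG78}.

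Let $D_e$ be the disk bundle over the torus with Euler number $e>0$, and let $Y_e=\partial D_e$. Put $\rho_e=\rho(Y_e,\mathrm{id})$.

\begin{lemma}\label{lem:nil}
The number $\rho_4$ is not an integer.
\end{lemma}

\begin{proof}
A cyclic cover of the base gives an unbranched $e$-fold cover $D_e\to D_1$. So $\rho_e\equiv e\rho_1\pmod\Z$ by (R4). The fiberwise third power is a $3$-fold cover $D_1\to D_3$, branched along the zero section, which has square $3$. So $\rho_1-3\rho_3\equiv\pm\frac83$. Hence $2\rho_4\equiv8\rho_1\equiv\mp\frac83\pmod\Z$.
\end{proof}

\subsection{The $\rho$-invariant of the cable}
The rational Alexander module of $K$ is cyclic of order
\[
t^4-3t^2+1=(t^2-t-1)(t^2+t-1).
\]
So it is a sum of two non-isomorphic simple modules. Let $S$ be either of them. It is two dimensional, and $t$ has determinant $-1$ on it. Thus $Z_{-1}(S)=\Lambda^2S$.

Since $-1$ is not a root of the Alexander polynomial, $H^*(M_K;\Q_{-1})$ and $H^*(E_K;\Q_{-1})$ vanish. By Lemma \ref{lem:lift}, the projection to $S$ determines a homomorphism
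\[
\phi_S\colon\pi_1M_K\to\Gamma_{-1}(S),
\]
unique up to conjugation.

\begin{proposition}\label{prop:cable}
$\rho(M_K,\phi_S)\neq0$.
\end{proposition}

\begin{proof}
Let $\pi=\pi_1E_J$. Its commutator subgroup $\pi'$ is free of rank two. The rational Alexander module of $J$ is simple over $\Q[t^{\pm2}]$, and it generates the Alexander module of $K$. So it maps isomorphically onto $S$. Hence a basis of $\pi'$ maps to two elements of the Heisenberg group $Q_{-1}(S)$ which project to a basis of $S$. It follows that the kernel of $\phi_S|_\pi$ is the characteristic subgroup $[\pi',[\pi',\pi']]$. In particular, $\phi_S$ is injective on the peripheral subgroup $\Pi=\langle\mu_J,\lambda_J\rangle$.

\emph{Step 1: the double cover.} Write $M_K=E_J\cup R$, where $R$ is the zero filling of the cable space. The cable space is Seifert fibered over an annulus with one exceptional fiber of order two. Its regular fiber is $\mu_J+2\lambda_J$ on $\partial E_J$, and has slope $2$ on $\partial E_K$. So $R$ is Seifert fibered over a disk with two exceptional fibers of order two. That is, $R$ is the twisted $I$-bundle over the Klein bottle.

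Let $\widehat M$ be the double cover of $M_K$ defined by $\psi$ modulo $2$. Since $\psi(\Pi)=2\Z$ and $\Pi$ has index two in $\pi_1R$, the preimage of $R$ is $T^2\times I$. So $\widehat M$ is the union of two copies of $E_J$, glued by the involution which the deck transformation induces on $T^2$. This involution reverses orientation, and it preserves $\psi$ and the fiber $\mu_J+2\lambda_J$. Therefore it acts by
\[
\lambda_J\mapsto-\lambda_J,\qquad\mu_J\mapsto\mu_J+4\lambda_J.
\]
The knot $J$ is negative amphichiral. So $E_J$ has an orientation-reversing diffeomorphism which preserves $\mu_J$ and inverts $\lambda_J$. Applying it to the second copy, we obtain
\[
\widehat M=E_J\cup_\gamma-E_J,\qquad\gamma(\lambda_J)=\lambda_J,\quad\gamma(\mu_J)=\mu_J\pm4\lambda_J.
\]
Let $\phi_0,\phi_1\colon\pi\to\Gamma_{-1}(S)$ be the restrictions of $\phi_S$ to the two copies, so that $\phi_1=\phi_0\circ\gamma$ on $\Pi$. Each is obtained from $\phi_S|_\pi$ by an automorphism of $\pi$ and a conjugation. So they have the same kernel. Hence $\Gamma_{-1}(S)$ embeds in the HNN extension
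\[
G=\langle\Gamma_{-1}(S),z\mid z\phi_0(g)z^{-1}=\phi_1(g)\text{ for }g\in\pi\rangle.
\]

\emph{Step 2: a cobordism to $Y_4$.} The torus bundle $Y$ with monodromy $\gamma$ is $Y_4$, up to orientation. Attach $E_J\times I$ to $Y\times I$, identifying $\partial E_J\times I$ with a product neighborhood of a fiber in $Y\times\{1\}$. The result $X$ is a cobordism from $Y$ to $\widehat M$, and
\[
\pi_1X=\langle\pi,z\mid zxz^{-1}=\gamma(x)\text{ for }x\in\Pi\rangle.
\]
The two copies of $E_J$ in $\widehat M$ carry the subgroups $\pi$ and $z\pi z^{-1}$. So $\phi_0$ and $z\mapsto z$ define a homomorphism $\pi_1X\to G$, which restricts to $\phi_S$ on $\widehat M$. It is injective on $\pi_1Y=\Pi\rtimes\langle z\rangle$, because $\phi_0$ is injective on $\Pi$ and the exponent sum of $z$ is well defined on $G$.

The space $X$ is homotopy equivalent to $Y\cup_{T^2}E_J$. Both $Y$ and $T^2$ are aspherical, with infinite amenable fundamental groups which inject into $G$. So their $L^2$-Betti numbers over $G$ vanish \cite[Theorem 6.37]{Luc02}. Those of $E_J$ vanish too, because $\phi_0$ is a nontrivial map to a PTFA group \cite[Proposition 2.11]{COT03}. By Mayer-Vietoris, $X$ is $L^2$-acyclic over $G$, and so its $L^2$-signature is zero. By (R1),
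\[
\rho(\widehat M,\phi_S)\equiv\pm\rho_4\pmod\Z.
\]

\emph{Step 3: conclusion.} The manifold $M_K$ bounds over $\Z$, so the cover $\widehat M\to M_K$ extends without branching. By (R4), $2\rho(M_K,\phi_S)\equiv\pm\rho_4\pmod\Z$. Lemma \ref{lem:nil} finishes the proof.
\end{proof}

\subsection{Proof of Theorem C}
Suppose that $mK$ is slice for some $m\geq1$, with slice disk exterior $W$ and $M=\partial W$. By Lemma \ref{lem:slice}, the map $H_1(\wt M;\Q)\to H_1(\wt W;\Q)$ is nonzero. So it is nonzero on the $S$-primary part for one of the two choices of $S$. Fix this $S$, and let $V$ be the $S$-primary summand of $H_1(\wt W;\Q)$.

The double cover of the homology circle $W$ is a mod $2$ homology circle. Hence $H^*(W;\Q_{-1})=0$. By Lemma \ref{lem:lift}, the projection to $V$ gives a homomorphism $\phi\colon\pi_1W\to\Gamma_{-1}(V)$. By (R2), $\rho(M,\phi)=0$.

Consider the $i$th copy of $E_K$ in $M$. The map from its rational Alexander module to $V$ is the projection to $S$, followed by a module map $g_i\colon S\to V$. Since $S$ is simple, each $g_i$ is zero or injective. The number $m'$ of injective ones is positive, by the choice of $S$.

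By the uniqueness in Lemma \ref{lem:lift}, the restriction of $\phi$ to this copy of $E_K$ is conjugate to $\Gamma_{-1}(g_i)\circ\phi_S$. In particular, it kills the longitude, so (R3) applies. If $g_i$ is injective, the summand contributes $\rho(M_K,\phi_S)$, by (R1). If $g_i=0$, it contributes the integral of the Levine-Tristram signature of $K$. This is zero, since the Alexander polynomial of $K$ has no roots on the unit circle. Therefore
\[
0=\rho(M,\phi)=m'\rho(M_K,\phi_S),
\]
which contradicts Proposition \ref{prop:cable}. \qed

\begin{remark0}
There is no conflict with the rational sliceness of $K$. The lift $\phi$ exists because $H^2(W;\Q_{-1})=0$. We deduced this from the mod $2$ homology of $W$, which is not controlled for a disk in a rational homology ball.
\end{remark0}

\end{document}
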